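\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vlined,ruled,titlenumbered,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\blank{{\mathbf d}}
\newcommand\eps{\varepsilon}
\newcommand\Prob{\mathbb P}
\newcommand\Ex{\mathbb E}
\DeclareMathOperator\plant{plant}
\DeclareMathOperator\flaw{flaw}

\title{Folding rainbow matchings\\to sample Latin rectangles in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give an exactly uniform sampler for $k\times n$ Latin rectangles that runs
in expected time $O(kn)$ whenever $k\le n/10^4$. The algorithm of McKay and
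Wormald (1991) requires $k=o(n^{1/3})$ and takes time $O(nk^3)$. More
generally, we sample tuples of permutations avoiding forbidden pairs of
entries, under the hypothesis of the Erdős--Spencer local lemma up to a
constant factor; this covers Latin transversals and graph packings. The method
adapts Bacher's sampler for $m$-Dyck paths: a folding bijection lets us recover
from a failed step instead of starting again.
\end{abstract}

\section{Introduction}

A $k\times n$ \emph{Latin rectangle} is an array whose $k$ rows are
permutations of $\{1,\dotsc,n\}$ and whose columns have no repeated symbol.
These arrays interpolate between derangements ($k=2$) and Latin squares
($k=n$). Godsil and McKay \cite{godsil} found their asymptotic number for
$k=o(n^{6/7})$, and a recent preprint extends the formula to $k=o(n)$
\cite{li}.

Latin rectangles belong to a wider family: tuples of permutations in which
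certain pairs of entries may not occur together or, equivalently,
\emph{rainbow perfect matchings} of a union of complete bipartite graphs. Other
members are the Latin transversals of an array and the packings of two graphs.
The lopsided local lemma of Erdős and Spencer \cite{erdos} shows that such
objects exist when each entry conflicts with at most $cn$ others, for a small
constant~$c$. This order is best possible, since the cyclic Latin square of
even order has no transversal. Under the same hypothesis, one object can be
found quickly by resampling \cite{harris,achlioptas}, but its distribution is
not uniform.

\bigskip

This paper is about drawing these objects uniformly. For Latin rectangles,
plain rejection takes time exponential in~$k^2$, and adding one uniform
compatible row at a time gives a biased result. McKay and Wormald \cite{mckay}
used switchings to obtain an exact sampler with expected time $O(nk^3)$ for
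$k=o(n^{1/3})$. To our knowledge, this range has not been extended since. A
rapidly mixing Markov chain would give an exact sampler \cite{gobel}, but we
know of no polynomial mixing bound for the chain of Jacobson and Matthews
\cite{jacobson}. Sampling versions of the local lemma
\cite{moitra,guo,jain} mostly concern independent variables. For permutations,
He, Qiu and Sun \cite{he} gave an approximate sampler, under a hypothesis
polynomially stronger than that of the local lemma.

We solve the exact sampling problem for forbidden pairs in the full range of the
local lemma, up to the value of the constant~$c$. For Latin rectangles with
$k\le n/10^4$, our sampler takes expected time $O(kn)$, which is proportional
to the size of the output. When $k=o(n)$, the number of random bits it reads is
also asymptotically optimal. We have not optimized the constant, and the method
does not reach Latin squares.

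The plan comes from Bacher's sampler for $m$-Dyck paths \cite{bacher}, which
builds on \cite{bbj} and was continued in \cite{florentine}. There, a path grows
one step at a time, with an exactly known distribution as a loop invariant.
After a failed step the path is still uniform in a suitable class. A bijection
between pointed paths and decorated paths then restores the invariant, the
number of decorations supplying exactly the right weight. We follow this plan
with a different bijection, in which a decoration is a Łukasiewicz word
describing a run of a resampling algorithm. Our repairs can fail in their turn,
but the failures form a subcritical process.

Several other ingredients are borrowed. The resampling is that of Moser and
Tardos \cite{moser}, in the form given for permutations by Harris and Srinivasan
\cite{harris}. Reconstructing a run backwards from a record coded by a lattice
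path is the entropy compression method \cite{esperet,achlioptas}. Keeping the
unexamined part of a rejected sample is the randomness recycler of Fill and
Huber \cite{fill}. Setting aside overloaded variables goes back to Beck
\cite{beck} and was used for sampling in \cite{jain}. What we add is to draw the
record at random and play it backwards, which moves a uniform sample from one
class to another with exactly known probabilities.

\bigskip

Section~\ref{sec:defs} introduces the matchings and words that we need, and
Section~\ref{sec:folding} gives the bijection. Section~\ref{sec:random}
describes and analyses the general sampler. Section~\ref{sec:latin} derives the
results on Latin rectangles, transversals and packings.

\section{Definitions} \label{sec:defs}

Let $1\le k\le n$, and let $K$ be the disjoint union of $k$ copies of
$K_{n,n}$, called \emph{blocks}. A perfect matching of~$K$ is a $k$-tuple of
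permutations. We are given a family of nonempty sets of edges, called
\emph{colours}. An edge may have several colours or none. A matching is
\emph{rainbow} if it has at most one edge of each colour. We assume that, for
some integer $D\ge1$,
\begin{equation} \label{hyp}
\sum_{\chi\ni g}|\chi|\le D\le\frac n{10^4}\qquad\text{for every edge $g$.}
\end{equation}
Taking colours of size two, this covers any system of forbidden pairs in which
each edge belongs to at most $D/2$ pairs. We let $w$, with $1\le w\le D$, be a
bound on the number of colours of an edge, and we set
\[
\eps=\frac{25D}{2n}\le\frac1{800},\qquad u=\frac1{1-\eps}.
\]
The word ``first'' always refers to orders fixed in advance.

\bigskip

The constraints will be switched on gradually. Some left vertices are
\emph{active}. An edge \emph{carries} its colours if its left end is active, and
carries none otherwise. The size $|\chi|$ always refers to the whole set~$\chi$.

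A \emph{state} is a pair $(V,B)$, where $V$ is a set of vertices with equally
many left and right vertices in each block, and $B$ is a set of \emph{banned}
colours. Let $\Omega(V,B)$ be the set of perfect matchings of $K[V]$ in which no
edge carries a banned colour and no two edges carry a common colour. For an
edge~$g$, we write $V-g$ and $V+g$ for $V$ with the ends of~$g$ removed or
added, and $m_g$ for the number of left vertices of~$V$ in the block of~$g$. The
\emph{load} of a vertex~$v$ is
\[
L(v)=\#\{(\chi,g):\chi\in B,\ g\in\chi,\ v\in g\}.
\]
The state is \emph{light} if $V$ has at least $n/2$ left vertices in each block
and $L(v)\le4D$ for all $v\in V$. Until the end of Section~\ref{sec:folding}, we
fix the active vertices and a light state.

\bigskip

A \emph{letter at} a vertex $v\in V$ is one of the following.
\begin{itemize}
\item The blank letter $\blank$. It has height $h=-1$ and weight $\pi=1$.
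\item A pair $(\chi,g)$, where $\chi\in B$ and $g\in\chi$ is an edge of $K[V]$
at~$v$. It has height~$1$ and weight $1/m_g$.
\item A triple $(\chi,g,g')$, where $g,g'\in\chi$ are disjoint edges of $K[V]$
and $v\in g$. It has height~$3$. Its weight is $1/(m_g(m_g-1))$ if $g$ and $g'$
are in the same block, and $1/(m_gm_{g'})$ otherwise.
\end{itemize}
Let $\rho$ be any perfect matching of $K[V]$, and let $g$ be its edge at~$v$. We
define a letter $\flaw(\rho,v)$ as follows. If $g$ carries a banned colour, it
is $(\chi,g)$ for the first such colour~$\chi$. Otherwise, if $g$ and another
edge $g'$ of~$\rho$ carry a common colour, it is $(\chi,g,g')$ for the first such
$\chi$ and then the first such~$g'$. Otherwise, it is~$\blank$.

To \emph{plant} an edge $ps$ in~$\rho$ is to replace the edges $pt$ and $qs$
of~$\rho$ by $ps$ and~$qt$; nothing changes if $ps\in\rho$. We write
$\plant_g$ for the map that plants~$g$. For a letter~$x$, the map $\plant_x$
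plants the zero, one or two edges of~$x$ in order.

\begin{lemma} \label{lem:plant}
A perfect matching of $K[V]$ that contains $g$ has exactly $m_g$ preimages under
$\plant_g$. One that contains the edges of a letter~$x$ has exactly $1/\pi(x)$
preimages under $\plant_x$. Both maps keep every edge that is disjoint from the
planted edges.
\end{lemma}

\begin{proof}
The preimages under $\plant_{ps}$ are obtained by exchanging the partners of
$p$ and~$q$, where $q$ is any left vertex of~$V$ in the block, possibly $p$
itself. If $g$ and $g'$ are disjoint, then $\plant_{g'}$ acts on the matchings
containing~$g$ as it does on the perfect matchings of $K[V-g]$. The numbers of
preimages therefore multiply as stated. The last claim holds by definition.
\end{proof}

Finally, fix an edge $e$ of $K[V]$. We form words by means of a stack, which
initially holds the two ends of~$e$. At step~$i$, we pop a vertex~$v_i$, choose
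a letter $x_i$ at~$v_i$, and push the ends of the edges of~$x_i$ in a fixed
order. The size of the stack changes by $h(x_i)$. An \emph{$e$-word} is a word
$W=x_1\dotsm x_r$ formed in this way that leaves the stack empty. It thus
describes a Łukasiewicz path from height~$2$ to height~$0$, with steps in
$\{-1,1,3\}$. Its weight is $\pi(W)=\prod_i\pi(x_i)$.

\section{The folding bijection} \label{sec:folding}

We now relate two kinds of objects. A \emph{pointed matching} is a matching
$\tau+e$ with $\tau\in\Omega(V-e,B)$, so that the edge~$e$ is exempt from all
constraints. To \emph{fold} it, choose a uniform preimage $\sigma_0$ of
$\tau+e$ under $\plant_e$, and put the ends of~$e$ on the stack. Then, for
$i=1,2,\dotsc$ and while the stack is not empty:
\begin{itemize}
\item pop $v_i$ and let $x_i=\flaw(\sigma_{i-1},v_i)$;
\item choose a uniform preimage $\sigma_i$ of $\sigma_{i-1}$ under
$\plant_{x_i}$;
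\item push the ends of the edges of~$x_i$.
\end{itemize}
We call the sequence $(\tau,\sigma_0,x_1,\sigma_1,\dotsc)$ a \emph{folding}
of~$\tau$.

In the other direction, let $\sigma\in\Omega(V,B)$ and let $W=x_1\dotsm x_r$ be
an $e$-word. To \emph{unfold} the pair $(\sigma,W)$, set
\[
\sigma_r=\sigma,\qquad \sigma_{i-1}=\plant_{x_i}(\sigma_i),\qquad
\tau=\plant_e(\sigma_0)-e.
\]
We call $(\sigma,W)$ a \emph{decorated matching}, and write
$(\sigma,W)\to\tau$, if $x_i=\flaw(\sigma_{i-1},v_i)$ for every~$i$ and
$\tau\in\Omega(V-e,B)$. For the shortest word $W=\blank\blank$, unfolding just
plants~$e$ and deletes it. Longer words produce the matchings~$\tau$ that this
single exchange reaches too seldom, or not at all.

\begin{theorem} \label{thm:fold}
The map sending a finite folding to the pair $(\sigma_r,x_1\dotsm x_r)$ is a
bijection onto the decorated matchings, whose inverse is unfolding. Moreover,
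every $\tau\in\Omega(V-e,B)$ satisfies
\begin{equation} \label{identity}
\sum_{(\sigma,W)\to\tau}\pi(W)=m_e.
\end{equation}
\end{theorem}

The proof and the sampler both use a \emph{random word}, which is drawn without
looking at any matching. At a vertex~$v$, there are at most $4D$ letters of
height~$1$ and at most $nD$ of height~$3$. Since the state is light and
$n\ge10^4$, we have
\begin{equation} \label{slots}
\sum_{x\ne\blank}u^{h(x)}\pi(x)
\le4D\cdot\frac{2u}n+nD\cdot\frac{u^3}{\frac n2(\frac n2-1)}
\le\frac{12.1\,D}n\le\eps.
\end{equation}
The blank letter has $u^{h}\pi=1-\eps$. We may therefore draw each letter~$x$
with probability $u^{h(x)}\pi(x)$, and \emph{abort} with the remaining
probability. We repeat this until the stack is empty or we abort. A sequence of
letters that leaves $h$ vertices on the stack is a prefix of the random word
with probability
\begin{equation} \label{prefix}
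u^{h-2}\prod_i\pi(x_i).
\end{equation}
In particular, each $e$-word $W$ is drawn with probability $u^{-2}\pi(W)$.

Let $X$ be the number of draws that are not blank, an abort included. There are
at most $2+4X$ draws in all, and the $j$th non-blank draw, if it exists, is among
the first $4j-2$. Hence, for $j\ge1$,
\begin{equation} \label{tail}
\Prob(X\ge j)\le\binom{4j-2}j\eps^j\le2\eps(16\eps)^{j-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
A \emph{violation} is an edge carrying a banned colour, or a pair of edges
carrying a common colour. We make three observations.
\begin{itemize}
\item \emph{Every violation in $\sigma_i$ has an edge that meets the stack after
step~$i$.} For $i=0$, the edges of $\sigma_0$ disjoint from~$e$ belong
to~$\tau$, which has no violation. If $x_i=\blank$, the edge at~$v_i$ is in no
violation, so popping $v_i$ preserves the property. If $x_i\ne\blank$, then
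$v_i$ is pushed back, so no vertex leaves the stack. By Lemma~\ref{lem:plant},
every edge of $\sigma_i\setminus\sigma_{i-1}$ meets an edge of~$x_i$, and hence
the stack. Consequently, a finite folding ends in $\Omega(V,B)$.

\item \emph{The first $i$ steps of a folding are determined by $x_1\dotsm x_i$
and~$\sigma_i$}, because the earlier matchings are recovered by planting.
Conversely, unfolding a decorated matching produces a finite folding by
definition. This gives the bijection. By Lemma~\ref{lem:plant}, given~$\tau$,
the first $i$ steps of a folding have probability
$m_e^{-1}\pi(x_1)\dotsm\pi(x_i)$.

\item \emph{Folding terminates almost surely.} Let $M$ be the number of perfect
matchings of $K[V]$. By the previous point and \eqref{prefix}, a folding of
$\tau$ has at least $i$ letters with probability at most $Mu^2$ times the
probability that the random word has at least $i$ letters. This tends to zero by
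\eqref{tail}.
\end{itemize}
The probabilities of the finite foldings of~$\tau$ thus add up to~$1$, which is
\eqref{identity}.
\end{proof}

To \emph{unfold $\sigma$ at~$e$}, we draw a random word~$W$ and return~$\tau$ if
$(\sigma,W)\to\tau$. In all other cases, the operation fails.

\begin{proposition} \label{prop:enum}
If $\sigma$ is uniform in $\Omega(V,B)$, then unfolding it at~$e$ returns each
$\tau\in\Omega(V-e,B)$ with probability
\begin{equation} \label{law}
\frac{m_e}{u^2\,|\Omega(V,B)|}.
\end{equation}
In every light state, we have
\begin{equation} \label{ratio}
m_e\,|\Omega(V-e,B)|\le u^2\,|\Omega(V,B)|.
\end{equation}
When $V$ is the whole vertex set and $B=\emptyset$, activating one more vertex
divides $|\Omega(V,B)|$ by at most~$u^2$. In particular, $K$ has at least
$(1-\eps)^{2kn}\,n!^k$ rainbow perfect matchings.
\end{proposition}

The inequalities are of the kind given by the local lemma. The sampler depends
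on the exact value \eqref{law}.

\begin{proof}
The word $W$ has probability $u^{-2}\pi(W)$, so \eqref{law} follows from
\eqref{identity}. For \eqref{ratio}, sum \eqref{identity} over~$\tau$ and use
$\sum_W\pi(W)\le u^2$ for each~$\sigma$. Just before a vertex $p$ is activated,
the number of matchings is $\sum_s|\Omega(V-ps,\emptyset)|$. None of these $n$
terms depends on whether $p$ is active, so we may bound each of them by
\eqref{ratio} with $p$ active. The last statement follows by activating the $kn$
left vertices in turn.
\end{proof}

\section{Random sampling} \label{sec:random}

The sampler starts from $k$ independent uniform permutations and activates the
left vertices one at a time. It maintains a state $(V,B)$, a matching
$\sigma\in\Omega(V,B)$, and a list $P$ of \emph{pending} edges, which form a
perfect matching of the vertices outside~$V$. When an activation creates a
conflict, the examined part of $\sigma$ is removed. We then return to the full
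class by two kinds of \emph{attempts}, each of which has a \emph{size}
$a\in(0,1]$.
\begin{itemize}
\item \emph{Lifting the ban on $\chi\in B$}, of size $a=|\chi|/D$. The target
state is $(V,B\setminus\{\chi\})$. Let $Z=1+2u^2|\chi|/n$. With probability
$1/Z$, propose $\sigma$ itself. Otherwise, draw $e\in\chi$ uniformly, and fail
unless $e$ is an edge of $K[V]$ that carries~$\chi$. Then fail with probability
$1-n/(2m_e)$. Finally, unfold $\sigma$ at~$e$ and propose $\tau+e$.

\item \emph{Reinserting $ps\in P$}, of size $a=1$, used only when
$B=\emptyset$. The target state is $(V+ps,\emptyset)$. Let $m=m_{ps}$ and
$Z=1+u^2m$. With probability $1/Z$, propose $\sigma+ps$. Otherwise, draw $e=qt$
uniformly among the $m^2$ edges of $K[V]$ in the block of~$ps$, unfold $\sigma$
at~$e$, and propose $\tau+pt+qs$.
\end{itemize}
An attempt \emph{succeeds} if it makes a proposal and that proposal lies in the
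class $\Omega$ of the target state. We then adopt the proposal and the target
state; after a reinsertion, we also delete $ps$ from~$P$. If the attempt fails,
$\sigma$ is left as it was. In both kinds of attempts, a valid proposal forces
$\tau\in\Omega(V-e,B)$, so this condition needs no separate test.

We must keep track of what an attempt learns about~$\sigma$. It reads $\sigma$
in only two ways. A \emph{lookup} returns the edge of~$\sigma$ at a given vertex.
A \emph{probe} returns the edge of~$\sigma$ that carries a given colour, or
reports that there is none. Planting an edge takes two lookups. To
\emph{inspect} an edge~$g$ of the matching $\rho$ under construction, we probe
the colours of~$g$ in order, and stop at the first one carried by another edge
of~$\rho$. Computing $\flaw(\rho,v)$ takes one lookup and at most one
inspection. To test a proposal, we check that its edges outside~$\sigma$ carry no
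colour banned in the target state, and we inspect those that carry colours.

An edge of $\sigma$ that has not yet been returned is still in~$\rho$, and it
differs from the inspected edge. An inspection therefore stops as soon as it
meets such an edge, so \emph{it returns at most one new edge of~$\sigma$}.

To \emph{remove} an edge of~$\sigma$, we delete it from~$\sigma$, delete its ends
from~$V$, append it to~$P$ and ban the colours it carries. After a failure, we
\emph{retract} in two phases.
\begin{enumerate}
\item Remove every edge returned during the failed step, and ban every colour
probed during it.
\item While some $v\in V$ has $L(v)>4D$, look up the edge at~$v$ and remove it.
The choice of~$v$ is made without reading~$\sigma$.
\end{enumerate}

\begin{algorithm}[htb]
\DontPrintSemicolon
\caption{Random rainbow perfect matching} \label{algo}
\KwIn{A family of colours on $K$ satisfying \eqref{hyp}}
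\KwOut{A uniform rainbow perfect matching of $K$}
$\sigma\leftarrow$ a uniform perfect matching of $K$, with no vertex active\;
$V\leftarrow$ all vertices; $B\leftarrow\emptyset$; $P\leftarrow\emptyset$\;
\ForEach{left vertex $p$}{
    look up the edge $g$ at $p$ and inspect it\; \label{line:test}
    \lIf{another edge carries a colour of $g$}{retract}
    activate $p$\;
    \While{$B\ne\emptyset$ or $P\ne\emptyset$}{
        \lIf{$|P|>n/2$}{restart the algorithm}
        \lIf{$B\ne\emptyset$}{attempt to lift the most recent ban}
        \lElse{attempt to reinsert the last edge of $P$}
        \lIf{the attempt failed}{retract}
    }
}
\Return{$\sigma$}\;
\end{algorithm}

Every attempt of Algorithm~\ref{algo} is made in a light state. Indeed, the
second phase of a retraction bounds the loads, lifting a ban lowers them, and
vertices return only when all loads are zero.

\begin{theorem} \label{thm:correct}
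Algorithm~\ref{algo} halts almost surely, and its output is uniform among the
rainbow perfect matchings of~$K$.
\end{theorem}

We measure time on a random access machine with words of $O(\log n)$ bits, on
which a uniform integer of that size can be drawn in constant expected time. The
input gives constant-time access to the list of colours of each edge and to the
list of edges of each colour. Tables indexed by colours are initialized lazily
\cite[Exercise~2.12]{aho}.

\begin{theorem} \label{thm:analysis}
The expected running time of Algorithm~\ref{algo} is $O(knw+kD^2)$.
\end{theorem}

Both theorems rest on a loop invariant. We say that the test on
Line~\ref{line:test} fails if it triggers a retraction. The \emph{history} of a
run records the success or failure of each test and attempt, the random choices
and answers in the failed ones, and the answers obtained during retractions. It
records nothing else about the successful steps. The history determines $V$,
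$B$, $P$ and the next step.

\begin{lemma} \label{lem:invariant}
Before each test or attempt, and at the end of the algorithm, $\sigma$ is
uniform in $\Omega(V,B)$ conditionally on the history. Given the history, a test
fails with probability at most $2\eps$, and an attempt of size~$a$ fails with
probability at most $4\eps a$.
\end{lemma}

\begin{proof}
The invariant holds initially. Assume that it holds before some step, and write
$\Omega=\Omega(V,B)$. There are four cases.
\begin{itemize}
\item \emph{A test succeeds.} This happens exactly when $\sigma$ belongs to the
subset of~$\Omega$ that remains valid once $p$ is active. Thus $\sigma$ is
uniform in that subset. By Proposition~\ref{prop:enum}, success has probability
at least $u^{-2}\ge1-2\eps$.

\item \emph{A ban is lifted.} A matching of the target class either belongs
to~$\Omega$ or has a unique edge~$e$ carrying~$\chi$. In the first case, it is
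proposed with probability $1/(Z|\Omega|)$. In the second, it equals $\tau+e$ with
$\tau\in\Omega(V-e,B)$, and by \eqref{law} it is proposed with probability
\[
\frac{2u^2|\chi|}{nZ}\cdot\frac1{|\chi|}\cdot\frac n{2m_e}\cdot
\frac{m_e}{u^2|\Omega|}=\frac1{Z|\Omega|}.
\]
The result is therefore uniform given success. Failure has probability at most
$1-1/Z\le2u^2aD/n\le\eps a$.

\item \emph{An edge is reinserted.} A matching of the target class that
contains~$ps$ is proposed with probability $1/(Z|\Omega|)$. Any other is uniquely
of the form $\tau+pt+qs$ with $\tau\in\Omega(V-qt,\emptyset)$, and it is proposed
with probability
\[
\frac{u^2m}Z\cdot\frac1{m^2}\cdot\frac m{u^2|\Omega|}=\frac1{Z|\Omega|}.
\]
Again the result is uniform given success. Applying \eqref{ratio} to the
edge~$ps$ in the light state $(V+ps,\emptyset)$, we find that success has
probability
\[
\frac{|\Omega(V+ps,\emptyset)|}{Z|\Omega|}
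\ge\frac{m+1}{u^2(1+u^2m)}\ge u^{-4}\ge1-4\eps.
\]

\item \emph{The step fails.} The step is a function of its answers and of random
numbers independent of~$\sigma$. Given the new history, $\sigma$ is therefore
uniform among the elements of~$\Omega$ that give the same answers. Let $R$ be the
set of returned edges, and let $(V',B')$ be the state after the first phase of
the retraction. An element of $\Omega$ gives the same answers if and only if it
contains~$R$ and no other edge of it carries a probed colour. These elements are
exactly the matchings $R\cup\rho$ with $\rho\in\Omega(V',B')$, so $\sigma-R$ is
uniform in $\Omega(V',B')$. The same argument applies to each lookup of the second
phase. After a failed test we have $p\notin V$, so activating $p$ does not change
the class.\qedhere
\end{itemize}
\end{proof}

We call \emph{recovery} the execution of the \textbf{while} loop that follows a
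failed test, up to its end or to a restart. The next lemma shows that recoveries
are short.

\begin{lemma} \label{lem:drift}
Given the history before the test, and given that the test fails, the recovery
ends almost surely. The expected total size of its attempts is at most~$28$, and
the expected number of edges removed, including those of the initial retraction,
is at most~$39$. It causes a restart with probability at most
$e^{(11-n/2)/1000}$.
\end{lemma}

\begin{proof}
We use the potential
\[
\Psi=|P|+\frac1D\Bigl(\sum_{\chi\in B}|\chi|+\sum_{v\in V}L(v)\Bigr).
\]
A colour $\chi$ contributes at most $2|\chi|$ to the sum of the loads. By
\eqref{hyp}, banning colours of a single edge raises $\Psi$ by at most~$3$, and
removing an edge raises it by at most~$4$. In the second phase of a retraction,
each removal also deletes a load greater than $4D$ from the last sum, so that
phase does not raise~$\Psi$. Altogether, a retraction raises $\Psi$ by at most
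$4$ per lookup and $7$ per inspection of the failed step. In particular,
$\Psi\le11$ when the recovery begins.

Consider an attempt of size~$a$, and put $X=0$ if it draws no word. It draws one
with probability at most~$a$, so \eqref{tail} gives
\begin{equation} \label{taila}
\Prob(X\ge j)\le2a\eps(16\eps)^{j-1}.
\end{equation}
The attempt plants at most $1+2X$ edges and checks at most $2+4X$ letters. Its
proposal has at most $3+4X$ edges outside~$\sigma$. It therefore makes at most
$4+8X$ lookups and $5+8X$ inspections. So a failure raises $\Psi$ by at most
$60+90X$, whereas a success lowers it by at least~$a$.

Let $\lambda=1/1000$, and let $\Delta$ be the change in~$\Psi$. Conditionally on
the history,
\[
\Ex\bigl(e^{\lambda\Delta}\bigr)-1\le
-(1-e^{-\lambda a})\,\Prob(\text{success})
+(e^{0.06}-1)\,\Prob(\text{failure})
+e^{0.06}\,\Ex\bigl(e^{0.09X}-1\bigr).
\]
By Lemma~\ref{lem:invariant} and $\eps\le1/800$, the first term is at most
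$-9.9\cdot10^{-4}a$ and the second is at most $3.1\cdot10^{-4}a$. By
\eqref{taila}, the third is at most
\[
e^{0.06}(e^{0.09}-1)\,\frac{2a\eps}{1-16\eps e^{0.09}}\le2.6\cdot10^{-4}a.
\]
Hence $\Ex(e^{\lambda\Delta})\le1-a/2500$.

Let $A$ be the total size of the attempts made so far. Since
$e^{\lambda\Psi}\ge1$, the process $e^{\lambda\Psi}+A/2500$ is a positive
supermartingale, and it starts at most at $e^{11\lambda}$. The final value of $A$
thus has expectation at most $2500(e^{11\lambda}-1)<28$. As every size is at
least $1/D$, the recovery ends almost surely. The final potential $\Psi_*$
satisfies $\Ex(e^{\lambda\Psi_*})\le e^{11\lambda}$. A restart requires
$\Psi_*>n/2$, so Markov's inequality gives the bound on its probability.
Jensen's inequality gives $\Ex(\Psi_*)\le11$. Finally, a removed edge is either
reinserted or still pending at the end, so at most $A+\Psi_*$ edges are removed.
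\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
Call \emph{run} the execution up to the output or the next restart. By
Lemma~\ref{lem:drift}, a run is almost surely finite, and it ends with a restart
with probability at most $n^2e^{(11-n/2)/1000}$. This is less than $1/2$ for
$n\ge10^5$. For smaller~$n$, all tests succeed with probability at least
$(1-2\eps)^{n^2}$, which is bounded below by a positive constant. The expected
number of runs is therefore
\begin{equation} \label{runs}
1+O\bigl(n^2e^{-n/2000}\bigr).
\end{equation}
Restarts are determined by the history. When a run returns, all vertices are
present, all left vertices are active and $B=\emptyset$. By
Lemma~\ref{lem:invariant}, its output is uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analysis}]
We store the edge of $\sigma$ at each vertex, the edge carrying each colour, and
the vertices of~$V$ in each block. For each vertex~$v$, we also store the list of
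pairs counted by $L(v)$. Bans are lifted in reverse order, so these lists are
stacks. The cost of a run has three parts.
\begin{itemize}
\item \emph{Initialization, tests and activations.} These cost $O(knw)$.

\item \emph{Attempts.} To draw a letter, we use $4D$ slots for the letters of
height~$1$ and $nD$ slots for those of height~$3$, each with the probability
assigned to it in \eqref{slots}. If the chosen slot holds a letter, we keep it
with the probability needed to obtain $u^{h(x)}\pi(x)$. This takes time $O(w)$.
Each planting or inspection takes time $O(w(1+X))$, since $\rho$ has $O(1+X)$
edges outside~$\sigma$. An attempt that draws a word thus takes time
$O(w(1+X)^2)$. Updating the lists when a ban is lifted takes time $O(|\chi|)$. By
\eqref{taila}, an attempt of size~$a$ has expected cost $O(aD)$.

\item \emph{Retractions.} These cost $O(D)$ per removed edge and per inspection.
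An attempt of size~$a$ makes $O(a)$ inspections on average.
\end{itemize}
By Lemma~\ref{lem:drift}, a recovery has expected cost $O(D)$. By
Lemma~\ref{lem:invariant}, a run has at most $2\eps kn=25kD$ recoveries on
average. We conclude with \eqref{runs}.
\end{proof}

\section{Latin rectangles, transversals and packings} \label{sec:latin}

To encode a Latin rectangle, we use one block for each row. The left vertex
$(i,j)$ is the cell in row~$i$ and column~$j$, and the right vertex $(i,s)$ is
the symbol~$s$ in row~$i$. The edge joining them has the single colour $(j,s)$.
The rainbow perfect matchings are then the $k\times n$ Latin rectangles. Let
$R_{k,n}$ be their number.

\begin{theorem} \label{thm:latin}
For $k\le n/10^4$, a uniform $k\times n$ Latin rectangle can be drawn in expected
time $O(kn)$. The expected number of random bits used is
\[
\Bigl(1+O\Bigl(\frac kn+\frac1{\log n}\Bigr)\Bigr)\log_2R_{k,n}.
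\]
\end{theorem}

No exact sampler uses fewer than $\log_2R_{k,n}$ bits on average \cite{knuth},
so the second estimate is asymptotically optimal for $k=o(n)$.

\begin{proof}
We run Algorithm~\ref{algo} with $D=k$ and $w=1$. Every attempt has size~$1$. By
Lemma~\ref{lem:drift} and \eqref{taila}, a recovery involves on average $O(1)$
attempts, letters, removals and bans. In the proof of
Theorem~\ref{thm:analysis}, the factor $D$ in the cost of a recovery then comes
only from maintaining the loads, which can be done faster here.

The load of a cell $(i,j)$ is the number of banned colours $(j,\cdot)$, and the
load of $(i,s)$ is the number of banned colours $(\cdot,s)$. Neither depends
on~$i$. We therefore keep one stack of banned colours for each column and one for
each symbol. Banning a colour, lifting a ban and reading a slot now take constant
time.

When a stack grows beyond $4k$, we scan its $k$ vertices and remove the edges at
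those still in~$V$. No vertex returns before $B$ is empty again, so a stack needs
to be scanned at most once in each period during which $B\ne\emptyset$. We charge
the scan to the more than $4k$ bans that the stack contains. Each ban is charged
at most twice. A recovery thus has expected cost $O(1)$, and the total is
$O(kn+k^2)=O(kn)$.

We now count random bits. A uniform integer among $i$ values costs at most
$\log_2i+2$ bits on average \cite{knuth}. The initial shuffles therefore cost at
most $k\log_2n!+2kn$ bits, and the tests cost none. Every random choice in an
attempt has rational probabilities with a denominator $n^{O(1)}$, and costs
$O(\log n)$ bits on average. The recoveries of a run thus cost $O(k^2\log n)$
bits on average. On the other hand, Proposition~\ref{prop:enum} gives
$\log_2R_{k,n}\ge k\log_2n!-O(k^2)$. The estimate follows from \eqref{runs}.
\end{proof}

The case of a single block gives sampling versions of two classical existence
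theorems, due to Erdős and Spencer \cite{erdos} and to Sauer and Spencer
\cite{sauer}. A \emph{Latin transversal} of an $n\times n$ array is a set of $n$
cells with distinct rows, columns and symbols. A \emph{packing} of two graphs $G$
and $H$ on $n$ vertices is a bijection between their vertex sets that sends no
edge of~$G$ to an edge of~$H$.

\begin{corollary}
If no symbol occurs more than $n/10^4$ times in an $n\times n$ array, a uniform
Latin transversal can be drawn in expected time $O(n^2)$. If the maximum degrees
of $G$ and $H$ satisfy $1\le\Delta_G\Delta_H\le n/(2\cdot10^4)$, a uniform
packing can be drawn in expected time $O(n\Delta_G\Delta_H)$.
\end{corollary}

\begin{proof}
For transversals, the colours are the sets of cells holding a given symbol. Their
lists are built in time $O(n^2)$, and $w=1$. For packings, the colours are the
pairs $\{ps,p's'\}$ such that $pp'$ is an edge of~$G$ and $ss'$ is an edge
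of~$H$. They are read from the adjacency lists, and we take $w=\Delta_G\Delta_H$
and $D=2w$. In both cases, Theorems~\ref{thm:correct} and~\ref{thm:analysis}
apply with $k=1$.
\end{proof}

The hypothesis \eqref{hyp} is used twice: it makes the random word exist, and it
makes recoveries subcritical. Sharper estimates would improve the
constant~$10^4$, but both arguments need $k$ to be a small fraction of~$n$.
Uniform sampling of Latin squares in polynomial time is not settled by this
method.

\end{document}
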